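\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\e}{\epsilon}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\bff}{{\mathbf f}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\bF}{{\mathbf F}}
\newcommand{\bn}{{\mathbf n}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\jX}{\langle X\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Persistence and instability of envelope solitons for two dimensional deep gravity waves}
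\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study envelope solitons for the gravity water wave equations in two space dimensions and infinite depth. For a wave packet of amplitude $\e$, the NLS approximation is known to hold on the time scale $\e^{-2}$. We prove that for every $N$ there are water waves which follow the NLS soliton for a time $\e^{-N}$. We also find the sharp time scale for the stability of these waves under very small perturbations. It is $\e^{-18}$, and beyond it they are unstable, with an explicit growth rate. The instability comes from an internal mode of the soliton, which is amplified by emitting long waves.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the long time behavior of wave packets at the surface of a two dimensional ideal fluid of infinite depth. We take the flow to be irrotational, with gravity as the only restoring force.

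Zakharov~\cite{zak} found that the envelope of a packet of amplitude $\e$ and width $\e^{-1}$ obeys the focusing cubic nonlinear Schr\"odinger equation (NLS) on the cubic time scale $\e^{-2}$. This was proved by Totz and Wu~\cite{TW}, and in a sharper form by Ifrim and Tataru~\cite{IT}. See also \cite{DSW} for finite depth and \cite{Su} for nondecaying envelopes.

The best known prediction of the NLS model is the envelope soliton, a packet which does not disperse. It was observed by Yuen and Lake~\cite{YL}. Dyachenko and Zakharov \cite{DZ,ZD} saw no decay in simulations of the full equations, and suggested that these waves are exact, stable breathers. The approximation theorems say little about this, since on the cubic time scale even a linear packet spreads only by a bounded factor.

Here we determine what happens on all polynomial time scales. The water wave equations have solutions which follow the NLS soliton for a time $\e^{-N}$, with $N$ arbitrary. These solutions are unstable. The growth rate is $(c+o(1))\e^{18}$ with an explicit $c>0$, and no perturbation grows at a faster exponential rate.

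\subsection{Water waves in holomorphic coordinates}

We use the formulation of Hunter, Ifrim and Tataru~\cite{HIT}. The surface is parametrized conformally by $Z=\alpha+W$, and $Q$ is the trace of the complex velocity potential. Both $W$ and $Q$ are \emph{holomorphic}, meaning that their spectrum lies in $(-\infty,0]$. If $P$ denotes the projection to negative frequencies, then $u=(W,Q)$ solves
\begin{equation}\label{ww}
\left\{
\begin{aligned}
& W_t+F(1+W_\alpha)=0,\\
& Q_t+FQ_\alpha-iW+P\left[\frac{|Q_\alpha|^2}{J}\right]=0,
\end{aligned}
\right.
\qquad F=P\left[\frac{Q_\alpha-\bar Q_\alpha}{J}\right],\quad J=|Z_\alpha|^2 .
\end{equation}
By \cite{HIT}, this system is locally well-posed for small data in $H^k$, $k\ge3$. Solutions can be continued, with their higher regularity, while the $H^3$ norm stays small. We will also use
\begin{equation}\label{coef}
R=\frac{Q_\alpha}{Z_\alpha},\quad b=F+\frac{\bar Q_\alpha}{J},\quad a=2\Im P[R\bar R_\alpha],\quad \fa=\frac{1+a}{J},\quad D_t=\partial_t+b\partial_\alpha .
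\end{equation}
Here $b$ is real, and solutions satisfy
\begin{equation}\label{euler}
D_tZ=\bar R,\qquad D_t\bar R=-i+i\fa Z_\alpha .
\end{equation}

\subsection{Envelope solitons}

The approximation theorem of \cite{IT} compares solutions of \eqref{ww}, for $|t|\le T\e^{-2}$, with the pair $(Y^\e,Y^\e)$, where
\[
Y^\e=\e\, e^{i(t-\alpha)}\,{\mathsf U}(\e^2t,\e(\alpha-\tfrac t2)),\qquad (i\partial_t+\tfrac18\partial_x^2){\mathsf U}=-\tfrac12{\mathsf U}|{\mathsf U}|^2 .
\]
The error is of size $\e^{3/2}$, while $\|Y^\e\|_{L^2}\approx\e^{1/2}$. From now on $\mathsf U$ is the soliton, so that
\[
Y^\e=\frac{i\e}{\sqrt2}\,\phi(X)e^{-i\theta},\qquad \phi=\sech,\quad X=\e\Big(\alpha-\frac t2\Big),\quad \theta=\alpha-\Big(1+\frac{\e^2}8\Big)t .
\]
A function of $(\theta,X)$ which is $2\pi$-periodic in $\theta$ is time periodic in the frame $x=\alpha-t/2$, with frequency $\omega=\frac12+\frac{\e^2}{8}$. We call such functions \emph{periodic}. A function is \emph{negligible} if it is $O(\e^j)$ for every $j$, in every Sobolev norm.

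In Section~\ref{s:nf} we correct $Y^\e$ to all orders. This gives a smooth, periodic, holomorphic pair $S=S^\e$ which solves \eqref{ww} with a negligible error, and satisfies
\[
\|S-(Y^\e,Y^\e)\|_{H^k}\lesssim_k\e^{\frac32}.
\]
We call $S$ the envelope soliton. Our first result is that exact solutions follow it for any polynomial time.

\begin{theorem}\label{t:exist}
Let $N\geq 1$. For $0<\e<\e_0(N)$ there is a smooth solution $u=(W,Q)$ of \eqref{ww} on $\{|t|\le\e^{-N}\}$ with $\|u(t)-S(t)\|_{H^N}\le\e^N$. In particular, for $N\ge2$,
\[
\|(W-Y^\e,Q-Y^\e)(t)\|_{H^N}\lesssim\e^{\frac32},\qquad |t|\le\e^{-N}.
\]
\end{theorem}

Our main result concerns the stability of these solutions. With $\zeta$ the Riemann zeta function, we set
\begin{equation}\label{gamma}
\kappa=\frac{96\,\zeta(3)}{\pi^3}-\frac{930\,\zeta(5)}{\pi^5}=0.570\ldots,\qquad \gamma=\frac{\pi^2\kappa}{2^{24}}\,\e^{18}.
\end{equation}

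\begin{theorem}\label{t:main}
There is an absolute constant $p_0$ with the following property. For each $0<\delta\le\frac18$ there are $k$ and $p_1$ such that, if $p\ge p_1$, $0<\e<\e_0(\delta,p)$ and
\[
T_\e=\frac p\gamma\log\frac1\e ,
\]
then the following holds for the holomorphic initial data with $\|u_0-S(0)\|_{H^k}\le\e^p$.

a) Stability: for all such data the solution exists up to time $(1-\delta)T_\e$, and satisfies
\[
\|u(t)-S(t)\|_{H^3}\le\e^{\delta^2p/2},\qquad 0\le t\le(1-\delta)T_\e .
\]

b) Instability: for some such data there is a time $0\le t\le(1+\delta)T_\e$ at which
\[
\inf_{t_0,\alpha_0\in\R}\|u(t)-S(t_0,\cdot+\alpha_0)\|_{L^2}\ge\e^{p_0}.
\]
\end{theorem}

Since $p_0$ does not depend on $p$, arbitrarily high powers of $\e$ are amplified to a fixed power, and the time this takes is $(1+o(1))T_\e$ for large $p$. The theorem applies equally to the solutions in Theorem~\ref{t:exist}, and to any exact breather with the same asymptotic expansion as $S$. We do not decide whether such breathers exist. We also do not treat perturbations comparable to the soliton, or follow the instability past the size $\e^{p_0}$. The rate $\gamma$ is far too small to be seen in the simulations mentioned above.

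For comparison, the longest lifespan that we know of for general Sobolev data of size $\e^{1/2}$ is $\e^{-3}$, due to Deng, Ionescu and Pusateri~\cite{DIP}. For focusing cubic model equations, Ifrim and Tataru~\cite{IT2} reach $\e^{-4}$. Neither result describes the shape of the solution. Long lived pulses for quasilinear wave equations were constructed by Groves and Schneider~\cite{GS} using spatial dynamics, a method which relies on locality. Higher order corrections to deep water solitons, and their radiation, were studied formally and numerically in \cite{Ak,Sl}.

There are three ingredients in the proofs.

\begin{itemize}
\item \emph{An internal mode.} The linearized NLS flow has a resonance at the edge of its continuous spectrum. We show that the nonlocal mean flow term of Dysthe~\cite{Dy} turns it into a bound state. This is expressed by the inequality $\kappa>0$. Such edge bifurcations are familiar for perturbed NLS equations \cite{KPCP,KS,CG}, though they need not occur \cite{MR}.

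\item \emph{Long wave radiation.} The mode has frequency about $\e^2/8$, so it resonates with free waves of wavenumber about $\e^4/64$. The two have opposite Krein signatures, which is a known source of instability \cite{Gr,CPV}. We compute their very weak coupling from an exact identity for harmonic moments of the fluid, in the spirit of \cite{BO} and of Lighthill's acoustic analogy~\cite{Li}.

\item \emph{Transversality.} All other waves cross the soliton only once. At bounded frequencies we combine this with the normal form of \cite{HIT}. At high frequencies we use a ghost weight as in Alinhac~\cite{Al}.
\end{itemize}

The proof has three steps. The first is the construction of $S$. The second and main step is the analysis of the linearized equation $\bw_t=\cA\bw$ around $S$, defined in Section~\ref{s:energy}. We write $\cU(t,s)$ for its evolution.

\begin{theorem}\label{t:lin}
Let $N\ge20$ and $0<\delta\le\frac18$. There is an $M$ such that, for small $\e$:

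a) $\|\cU(t,s)\|_{H^M\to L^2}\le\e^{-M}e^{(1+\delta)\gamma(t-s)}$ for $t\ge s$.

b) There is a complex solution $e^{\lambda t}\bv$ with $\bv$ periodic and $|\Re\lambda-\gamma|\le\delta\gamma$, such that $\sup_t\|\bv\|_{L^2}=1$ and $\|\bv\|_{H^k}\le\e^{-C_k}$ for each $k$.

c) There are a finite dimensional space $\mathcal E$ of smooth solutions and operators $\cU^u(t,s)$, with $\cU^u(\cdot,s)\bw_0\in\mathcal E$, such that
\begin{align*}
\|\cU(t,s)-\cU^u(t,s)\|_{H^M\to L^2}&\le\e^{-M}e^{\e^N(t-s)}, && t\ge s,\\
\|\cU^u(t,s)\|_{H^M\to H^k}&\le\e^{-M-C_k}, && t\le s .
\end{align*}
\end{theorem}

The third step is the passage to the nonlinear equation. There we follow the usual scheme for nonlinear instability \cite{GuS}, and use a topological choice of the data as in \cite{CMM}.

Section~\ref{s:nf} constructs $S$, and Section~\ref{s:energy} contains the energy estimates. In Section~\ref{s:red} we reduce the Floquet problem to the linearized NLS equation. Section~\ref{s:mode} treats the internal mode and its radiation. Theorem~\ref{t:lin} is proved in Section~\ref{s:lin}, and Theorems~\ref{t:exist} and~\ref{t:main} in Section~\ref{s:exact}.

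\section{Normal forms and the approximate solution}\label{s:nf}

\subsection{The normal form}
Write \eqref{ww} as $u_t=\mathcal F(u)=Lu+\mathcal N(u)$, where $Lu=(-Q_\alpha,iW)$. The nonlinearity $\mathcal N=(G,K)$ depends only on $u_\alpha$. As found in \cite{HIT}, the variable
\[
\tilde u=(\tilde W,\tilde Q)=\Phi(u):=u-2P[\Re W\,u_\alpha]
\]
solves an equation with no quadratic terms, namely $\tilde u_t=L\tilde u+\mathcal C(u)$, with
\begin{equation}\label{C}
\mathcal C(u)=(\tilde G,\tilde K)=\mathcal N^{(\ge3)}(u)-2P\big[\Re G\,u_\alpha+\Re W\,\mathcal N(u)_\alpha\big].
\end{equation}
The cubic terms which contain exactly one conjugate are computed in \cite[Section 4]{IT}. With $G^{(2)}=P[Q_\alpha\bar W_\alpha-\bar Q_\alpha W_\alpha]$, they are
\begin{equation}\label{res}
\tilde G^{res}=-(WG^{(2)})_\alpha,\qquad \tilde K^{res}=P[\bar WQ_\alpha^2]_\alpha-Q_\alpha G^{(2)}+WP[|Q_\alpha|^2]_\alpha .
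\end{equation}
Eliminating $\tilde W$ gives
\begin{equation}\label{second}
\tilde Q_{tt}+i\tilde Q_\alpha=i(\tilde G-i\tilde K_t).
\end{equation}
On periodic functions we have $\partial_\alpha=\partial_\theta+\e\partial_X$ and $\partial_t=-(1+\frac{\e^2}8)\partial_\theta-\frac\e2\partial_X$. Let $D_X=-i\partial_X$. If $\lambda=-i\e^2z/8$ and $\mu^2=1-z$, we obtain the exact identity
\begin{equation}\label{Dmu}
\big((\lambda+\partial_t)^2+i\partial_\alpha\big)\big(e^{-i\theta}f(X)\big)=-\frac{\e^2}4e^{-i\theta}\cD_\mu f,\qquad \cD_\mu=\Big(D_X-\frac{\e\mu^2}4\Big)^2+\mu^2 .
\end{equation}

\subsection{Formal series}
Let $\mathcal R$ be the algebra of smooth functions $g$ for which $g(1/X)$ extends smoothly to $X=0$, with value zero. It is invariant under $\partial_X$, and also under $P$, as one sees by the Cayley transform. If $g\in\mathcal R$ is $O(X^{-2})$ and has mean zero, then $Pg=O(X^{-2})$ and $g$ has a primitive in $\mathcal R$. The mean is automatically zero when such a $g$ is holomorphic.

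We use formal series $g=\sum_j\e^j\sum_ne^{-in\theta}g_{jn}(X)$, with finite inner sums. The $g_{jn}$ are Schwartz functions for $n\neq0$, and $g_{j0}\in\mathcal R$. The coefficient $g_n$ of $e^{-in\theta}$ is the $n$-th \emph{harmonic}. The projection $P$ keeps the harmonics $n>0$, removes those with $n<0$, and acts in $X$ on $g_0$. For actual functions this rule has a negligible error.

A series $u$ is \emph{symmetric} if $u(-\theta,-X)=-\overline{u(\theta,X)}$. This is the time reversal symmetry of \eqref{ww}, and $\Phi$ preserves it. For a symmetric holomorphic series $u=O(\e)$,
\begin{equation}\label{decay}
\text{all coefficients of } u_\alpha,\ u_t,\ F,\ G,\ b,\ a\ \text{ are } O(\jX^{-2}).
\end{equation}
Indeed, $(Q_\alpha-\bar Q_\alpha)/J$ is odd in $(\theta,X)$, so its zero harmonic has mean zero. This gives the claim for $F$, $G$ and $b$. For $a$, we use that $\Re(R\bar R_\alpha)$ is a derivative, and that $2\Im P[ig]=g$ for real $g$.

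The next lemma identifies the part of Dysthe's equation that we need.

\begin{lemma}\label{l:dysthe}
Suppose that $\tilde Q=\frac{i\e}{\sqrt2}Ue^{-i\theta}+O(\e^3)$ and $\tilde W=-i\tilde Q_t+O(\e^3)$. Then
\[
-\frac4{\e^2}(\tilde G-i\tilde K_t)_1=\frac\e{\sqrt2}\Big(2|U|^2U+\e\,\mathcal N_1(U)+O(\e^2)\Big),
\]
where, for some real constants $c_1,c_2$,
\[
\mathcal N_1(U)=-2U|D_X||U|^2+c_1|U|^2D_XU+c_2U^2D_X\bar U .
\]
\end{lemma}

\begin{proof}
The quartic terms, and the quadratic part of $\Phi^{-1}$, contribute only even harmonics at order $\e^4$. So it suffices to evaluate \eqref{res} on the first harmonic. Let $A=U/\sqrt2$. Modulo $O(\e^3)$, the first harmonics of $Q_\alpha$ and $W_\alpha$ are $\e(A-\e D_XA)$ and $\e(A-\frac32\e D_XA)$. Hence, to leading order,
\[
G^{(2)}=\tfrac12\e^3D_XP|A|^2,\qquad P[|Q_\alpha|^2]_\alpha=i\e^3D_XP|A|^2 .
\]
The three terms in \eqref{res} containing these expressions add up to
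\[
-2\e^4AD_XP|A|^2=\e^4A(|D_X|-D_X)|A|^2 .
\]
The remaining term is $-\e^3|A|^2A$, plus local terms of order $\e^4$ with one derivative. Finally, $-i\partial_t=1-\frac\e2D_X+O(\e^2)$ on the first harmonic.
\end{proof}

\subsection{Construction of the soliton}
Let $L_+=-\partial_X^2+1-6\phi^2$ and $L_-=-\partial_X^2+1-2\phi^2$. Their kernels are spanned by $\phi'$ and $\phi$, respectively. So $L_+$ is invertible on even Schwartz functions, and $L_-$ on odd ones.

We construct a symmetric holomorphic series $\tilde u$ which solves the normal form equation. Let $(\mathfrak r,\mathfrak r')$ be its residual. Assume inductively that
\[
(\mathfrak r,\mathfrak r')=O(\e^j),\qquad (\partial_t\mathfrak r'+i\mathfrak r)_1=O(\e^{j+1}).
\]
For $j=3$ this holds with $\tilde Q=Y^\e$ and $\tilde W=-i\tilde Q_t$, by \eqref{Dmu}, Lemma~\ref{l:dysthe} and $-\phi''+\phi=2\phi^3$. We pass to $j+1$ by the following corrections.

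\begin{itemize}
\item In the harmonics $n\ge2$, the operator $\partial_t-L$ is invertible at leading order, since $n^2\ne n$. We correct $\tilde u_n$ at order $\e^j$.

\item In the zero harmonic, $\partial_t-L$ acts as $(\e\tilde Q_0'-\frac\e2\tilde W_0',\,-i\tilde W_0-\frac\e2\tilde Q_0')$. The leading coefficient of $\mathfrak r_0$ is the same as for the original equation, so it is $O(X^{-2})$ by \eqref{decay}. It therefore has a holomorphic primitive in $\mathcal R$. We correct $\tilde Q_0$ at order $\e^{j-1}$, and then $\tilde W_0$ at order $\e^j$.

\item In the first harmonic we add $\frac{i}{\sqrt2}\e^{j-1}U_{j-2}$ to $\tilde Q_1$, and the matching term to $\tilde W_1$. The second residual above is removed by solving for $L_+\Re U_{j-2}$ and $L_-\Im U_{j-2}$. By symmetry the right hand sides are even and odd, respectively, so this is possible. A correction of $\tilde W_1$ at order $\e^j$ then removes $\mathfrak r_1'$, and with it $\mathfrak r_1$.
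\end{itemize}

The first two corrections change $\mathcal C$ only at order $\e^{j+2}$, so the induction closes. It gives $\tilde Q_1=\frac{i\e}{\sqrt2}(\phi+\e U_1+\cdots)$, where
\begin{equation}\label{U1}
L_+\Re U_1=-2\phi|D_X|\phi^2,\qquad \Re U_1\text{ is even},\qquad \Im U_1\text{ is odd}.
\end{equation}
The other harmonics of $\tilde u$ are $O(\e^3)$. For the series $u=\Phi^{-1}(\tilde u)$ it follows that
\begin{equation}\label{harm}
W_2=\tfrac i2\e^2\phi^2+O(\e^3),\qquad W_0,\,Q_0=O(\e^2).
\end{equation}

Fix an even cutoff $\chi$, supported in $[-\frac14,\frac14]$ and equal to $1$ on $[-\frac18,\frac18]$. We apply $\chi(\e D_X)$ to the harmonics $n\ge1$ of $u$, and sum the series by Borel's lemma. This defines $S$. It is holomorphic and symmetric, and $S_t-\mathcal F(S)$ is negligible.

We say that a periodic function is \emph{localized} if all its $(\theta,X)$ derivatives are $O(\jX^{-2})$, uniformly in $\e$. Modulo negligible errors, the quantities in \eqref{decay} for $u=S$ are $\e$ times localized functions, and so is $\e^{-1}G$. For $S$ itself we only have the bound $O(\e\jX^{-1})$.

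\section{Energy estimates}\label{s:energy}

\subsection{The linearized equation}
Let $\bw=(w,q)$ be a linearized solution around a solution of \eqref{ww}, and set $r=q-Rw$. By \cite[Section 2]{HIT},
\[
D_tw+\frac{r_\alpha+R_\alpha w}{\bar Z_\alpha}\in Z_\alpha\R,\qquad D_tr-i\frac{1+a}{Z_\alpha}w\in i\R .
\]
We introduce the real variables
\[
T\bw=(h,\psi)=\big(\Im(w\bar Z_\alpha),\,\Re r\big),\qquad w=2iZ_\alpha P[h/J],\quad r=2P\psi .
\]
Using $D_t\bar Z_\alpha=R_\alpha-b_\alpha\bar Z_\alpha$ and $\Im r_\alpha=-|D|\psi$, we obtain
\begin{equation}\label{L}
h_t+(bh)_\alpha-|D|\psi=0,\qquad \psi_t+b\psi_\alpha+\fa h=0 .
\end{equation}
This is the conformal version of the linearized system of Lannes~\cite{La}.

From now on $T$, $Z$ and $R$ are those of $S$, and $b$, $\fa$ are Borel sums of their formal series. Thus $\e^{-1}b$ and $\e^{-1}(\fa-1)$ are real and localized. We let $\bw_t=\cA\bw$ be the equation \eqref{L} written in the variable $\bw$. The computation above is an algebraic identity, up to terms containing $S_t-\mathcal F(S)$. Hence $\cA-\mathcal F'(S)$ is $O(\e^\infty)$ as a map $H^{k+2}\to H^k$. Likewise, \eqref{euler} holds with negligible errors.

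The system \eqref{L} is well-posed in $H^k\times H^{k+\frac12}$. The energy $\int\fa|h|^2+\bar\psi|D|\psi+\e^2|\psi|^2$ and its higher order versions grow at most like $e^{C\e|t|}$.

We will allow complex $(h,\psi)$. This amounts to replacing $(\bar w,\bar q)$ by independent antiholomorphic functions $(w^*,q^*)$, which we include in $\bw$. Statements about $(w,q)$ are then understood to come with their counterparts for $(w^*,q^*)$.

\subsection{The ghost weight}
Fix $N\ge20$ and $\nu=\frac1{100N}$. Implicit constants may depend on $N$ and on the number of derivatives. We set
\[
\|g\|_-=\|\jX^{-\frac12-\nu}g\|_{L^2},\qquad \|g\|_+=\|\jX^{\frac32-\nu}g\|_{L^2}.
\]
The measure is $dX$ at fixed time, and $\frac{d\theta}{2\pi}dX$ for periodic functions. We denote the corresponding spaces by $L^2_\pm$, and by $H^s_\pm$ the associated Sobolev spaces with derivatives in $\alpha$. Then $L^\infty\subset L^2_-$ and $L^2_+\subset L^1$ in the variable $X$, and localized functions multiply $L^2_-$ into $L^2_+$. Also, $P$ is bounded on $\jX^{-\frac12+\nu}L^2$, since $\jX^{1-2\nu}$ is an $A_2$ weight. Our local norms for $\bw$ are
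\[
\|\bw\|_{k,-}=\|(w,q_\alpha,w^*,q^*_\alpha)\|_{H^k_-}.
\]
Let $\Lambda$ be a multiplier with a smooth, positive, even symbol which equals $|\xi|^{1/2}$ for $|\xi|\ge1$.

\begin{lemma}\label{l:ghost}
Consider the system
\begin{equation}\label{gen}
D_th-\Lambda^2\psi=c_1h+f_1,\qquad D_t\psi+\fa h=c_2\psi+f_2 ,
\end{equation}
with $b,\fa$ real. Suppose that each of $b,\fa-1,c_1,c_2$ is $\e$ times a localized function, plus an error of size $\eta\le\e$ in $C^3_{t,\alpha}$. Then there is an energy $E\approx\|(h,\Lambda\psi)\|_{L^2}^2$ such that
\[
\frac{dE}{dt}+\e\|(h,\Lambda\psi)\|_-^2\le C\Big(\e\|(\Lambda^{-1}h,\psi)\|_-^2+\eta E+\int|hf_1|+|\Lambda\psi\,\Lambda f_2|\,dX\Big).
\]
\end{lemma}

\begin{proof}
Let $\psi_1=\Lambda\psi$, and define
\[
E=\int\rho\,(\fa|h|^2+|\psi_1|^2)\,dX,\qquad \rho=\exp\Big(C_0\int_{-\infty}^X\langle Y\rangle^{-1-2\nu}dY\Big).
\]
We have $D_t\psi_1+\Lambda(\fa h)=(c_2-\frac12b_\alpha)\psi_1+\Lambda f_2$, modulo two types of commutator remainders. One has order $-1$ in $\psi_1$ and coefficients $O(\e\jX^{-2})$. The other has order $0$ and size $\eta$.

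In $dE/dt$, the two terms of order $\frac12$ combine into $2\Re\int\fa\bar h\,[\rho,\Lambda]\psi_1$. This commutator has order $-\frac12$, and its symbol is $O(\e\jX^{-1-2\nu})$. The terms of order zero are bounded by
\[
\int\big(D_t\rho+C(\e\jX^{-2}+\eta)\rho\big)(\fa|h|^2+|\psi_1|^2),
\]
with $C$ independent of $C_0$. Since $D_tX=\e(b-\frac12)$, we have $D_t\rho\le-\frac14C_0\e\jX^{-1-2\nu}\rho$. We choose $C_0$ large, and apply Cauchy--Schwarz to the lower order terms.
\end{proof}

\subsection{The Floquet problem}
For $\Re\lambda>0$ we consider the operator $\cP_\lambda=\lambda+\partial_t-\cA$ on periodic functions. Let $\cX^k$ be the space of those with $T\bw\in L^2_t(H^k\times H^{k+\frac12})$.

\begin{proposition}\label{p:hi}
a) For $k\ge3$, $\cP_\lambda$ is Fredholm of index zero on $\cX^k$, and its kernel consists of smooth functions. It is invertible for $\Re\lambda\ge C\e$.

b) If $\Re\lambda\ge\e^N$ and $\cP_\lambda\bw=\bF_1+\bF_2$, then
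\begin{align}
\|\bw\|_{k,-}&\lesssim\|\bw\|_{0,-}+\e^{-1}\|T\bF_1\|_{H^{k+3}_+}+\e^{-N}\|\bF_2\|_{H^{k+3}},\label{hi}\\
\|\bw\|_{H^k}&\lesssim\e^{-3N}\big(\|\bw\|_{k+3,-}+\|\cP_\lambda\bw\|_{H^{k+3}}\big).\label{glob}
\end{align}

c) A smooth solution of \eqref{L} which decays exponentially as $t\to-\infty$ satisfies
\[
\|\bw(t)\|_{H^k}\le\e^{-C_k}\|\bw\|_{L^2((-\infty,t]\times\R)} .
\]
\end{proposition}

\begin{proof}
Let $\Pi$ be a smooth cutoff to $|\xi|\ge1$, equal to $1$ for $|\xi|\geq 2$. If $(h,\psi)$ solves \eqref{L} with a source, then $\Pi\partial_\alpha^k(h,\psi)$ solves \eqref{gen} with $\eta=0$, $c_1=-(k+1)b_\alpha$ and $c_2=-kb_\alpha$. The remaining commutators contribute to $(f_1,\Lambda f_2)$ terms whose $L^2_+$ norm is at most $C\e\|(h,\psi_\alpha)\|_{H_-^{k-1/2}\times H^{k-1}_-}$. By Lemma~\ref{l:ghost} and interpolation,
\begin{equation}\label{Ek}
\frac{dE_k}{dt}+\frac\e C\|(h,\psi_\alpha)\|^2_{H^k_-\times H_-^{k-1/2}}\le C\e\|(h,\psi_\alpha)\|_{H^{-2}_-}^2+\text{source terms}.
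\end{equation}
This gives (c).

Next apply \eqref{Ek} to $e^{\lambda t}\bw$, multiply by $e^{-2t\Re\lambda}$, and integrate over a period. The first term becomes $2\Re\lambda\int E_k\,dt$. The high frequencies of $w$ and $r_\alpha$ are those of $2iPh+O(\e)(w,w^*)$ and $2P\psi_\alpha$, and $\Pi P$ is bounded on the weighted spaces. So \eqref{hi} follows. For \eqref{glob}, we treat the terms with $b$ and $\fa-1$ in \eqref{L} as sources. We then invert the constant coefficient system, at a cost of $(\Re\lambda)^{-2}$ and one derivative.

Using the first argument for high frequencies and the second for low frequencies, we also get
\[
\|\bw\|_{\cX^k}\le C_{\e,\lambda}\big(\|\cP_\lambda\bw\|_{\cX^k}+\|(h,\psi_\alpha)\|_{H^{-2}_-}\big).
\]
The last norm is compact with respect to the graph norm, so $\cP_\lambda$ is semi-Fredholm for $\Re\lambda>0$. It is invertible for $\Re\lambda\ge C\e$ by the basic energy bound, hence its index is zero. As this holds for all $k$, the kernel does not depend on $k$.
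\end{proof}

\subsection{High frequencies in the nonlinear equation}
Lemma~\ref{l:ghost} also gives a polynomial bound for solutions which stay near $S$.

\begin{proposition}\label{p:top}
Let $k\ge10$, and let $u$ solve \eqref{ww} on a time interval of length at most $\e^{-N}$. Assume that $\|u-S\|_{H^{10}}\le\e^N$ on this interval, and that $\|u\|_{H^{k+1}}\le1$ initially. Then $\|u\|_{H^k}\le\e^{-C}$, with $C=C(k,N)$.
\end{proposition}

\begin{proof}
In this proof the coefficients \eqref{coef} are those of $u$. With $\ell=\log Z_\alpha$, the differentiated system of \cite{HIT} reads
\[
D_t\ell+e^{-\bar\ell}R_\alpha=\mathcal M,\qquad D_tR=i-i(1+a)e^{-\ell},
\]
where $P\mathcal M=P[Re^{-\bar\ell}\bar\ell_\alpha+\bar R_\alpha e^{-\ell}]$ and $b=2\Re P[Re^{-\bar\ell}]$. Put $n=k-1$, $(v,r)=\partial_\alpha^n(\ell,R)$ and $I_s=\|(\ell,R)\|_{H^s\times H^{s+1/2}}$.

We apply $P\partial_\alpha^n$ to both equations. Under $P$, the frequency of an antiholomorphic factor is at most that of the remaining product. Since $u$ is bounded in $H^{10}$, the terms where such a factor takes the top derivatives are of lower order. So are the commutators of $P$ with the coefficients. The Moser estimates then give
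\begin{align*}
D_tv+e^{-\bar\ell}r_\alpha&=-(nb_\alpha+e^{-\ell}\bar R_\alpha)v+O_{L^2}(I_{n-\frac12}),\\
D_tr-i(1+a)e^{-\ell}v&=-(nb_\alpha+2\Re(e^{-\ell}\bar R_\alpha))r+O_{H^{1/2}}(I_{n-\frac12}).
\end{align*}
Hence $(h,\psi)=(-iv,e^{-\bar\ell}r)$ solves \eqref{gen}, with $\eta\lesssim\e^N$ and $\|(f_1,\Lambda f_2)\|_{L^2}\lesssim I_{n-1/2}$. We also have $I_n^2\lesssim E+1$ (using the measure $d\alpha$), and $I_{n-1/2}\le\e^NI_n+\e^{-C}$ by interpolation. Lemma~\ref{l:ghost} yields $dE/dt\lesssim\e^NE+\e^{-C}$, and we conclude by Gronwall's inequality.
\end{proof}

\section{Reduction to the linearized NLS equation}\label{s:red}

We now study $\cP_\lambda$ for
\begin{equation}\label{range}
\e^N\le\Re\lambda\le C\e,\qquad -\omega/2\le\Im\lambda\le0 .
\end{equation}
The other values of $\Im\lambda$ follow by conjugation and $i\omega$-periodicity. We write
\[
\lambda=-i\e^2z/8,\qquad \mu^2=1-z,\qquad \mu_*^2=1+z,\qquad \Re\mu,\ \Re\mu_*>0 .
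\]
Then $\Re z\ge0$ and $\Im z\ge\e^N$.

Three special source terms will be needed. The first two, $\bs_1=\e^{-1}\partial_\theta S$ and $\bs_2=\e^{-1}\partial_XS$, come from the translation symmetries, so $\cP_0\bs_j$ is negligible. The third is defined by $T\be=\frac12e(X)e^{-i\theta}(1,i)$, where $e$ is a fixed real Schwartz function with $\int e\tanh^2X\,dX=1$.

Throughout this section and the next we consider a sequence $\e\to0$, with $\lambda$ as in \eqref{range}, and smooth periodic $\bw$ such that
\begin{equation}\label{seq}
\cP_\lambda\bw=\e^2(d\,\be+d_1\bs_1+d_2\bs_2)+\text{negligible},\qquad \|\bw\|_{0,-}+|d|+|d_1|+|d_2|\lesssim1 .
\end{equation}
We pass to subsequences freely. By Proposition~\ref{p:hi},
\begin{equation}\label{bdd}
\|\bw\|_{k,-}\lesssim1,\qquad \|\bw\|_{H^k}\lesssim\e^{-3N}.
\end{equation}
All the constant coefficient operators inverted below have inverses of size $\e^{-C}$. Thus negligible errors remain negligible, and we omit them.

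\subsection{The envelope}
Let $\tilde\bw=\Phi'(S)\bw$. The \emph{core} of $\tilde\bw$ is obtained by applying $\chi(\e D_X)$ to the harmonic $1$ of $(\tilde w,\tilde q)$ and to the harmonic $-1$ of $(\tilde w^*,\tilde q^*)$. The \emph{envelope} of $\bw$ is
\[
\bff=(f,f^*)=\chi(\e D_X)(-i\tilde q_1,\ i\tilde q^*_{-1}).
\]
To leading order, the envelopes of $\be$ and $\bs_j$ are $(e,0)$ and $\bk_j/\sqrt2$, where $\bk_1=(-i\phi,i\phi)$ and $\bk_2=(\phi',\phi')$.

Let $V+\e V_1+O(\e^2)$ be the linearization at $U=\phi+\e U_1$ of $2|U|^2U+\e\mathcal N_1(U)$, paired with its conjugate. Thus
\[
V=\phi^2\begin{pmatrix}4&2\\2&4\end{pmatrix}.
\]
We also write $\sigma_3=\mathrm{diag}(1,-1)$, and $\cD^*_{\mu_*}$ for $\cD_{\mu_*}$ with $D_X$ replaced by $-D_X$.

\begin{proposition}\label{p:red}
a) We have $\|\bw\|_{0,-}\lesssim\|\bff\|_-+o(1)$, and
\begin{equation}\label{core}
(\cD_\mu f,\ \cD^*_{\mu_*}f^*)=\bg=(g,g^*),\qquad \|\bg\|_+\lesssim1 .
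\end{equation}

b) Suppose that $z$ is bounded. Then every $\partial_X^j\bw$ satisfies \eqref{bdd}, and $\tilde\bw$ differs from its core by $o(\e)$ in the norms $\|\cdot\|_{k,-}$. Moreover, in $L^2_+$,
\begin{equation}\label{gexp}
\bg=V\bff+\e V_1\bff-8i\sigma_3\Big(d\,(e,0)+\sum\frac{d_j\bk_j}{\sqrt2}\Big)+o(\e)+O\Big(\e|d|+\e\sum|d_j|\Big).
\end{equation}
\end{proposition}

\begin{proof}
\emph{The normal form equation.} We have $\tilde\bw-\bw=-2P[\Re W\,\bw_\alpha+\Re w\,S_\alpha]$, so
\begin{equation}\label{diff}
\|\tilde\bw-\bw\|_{H^k}\lesssim\e .
\end{equation}
Linearizing the normal form equation gives
\begin{equation}\label{nfl}
(\lambda+\partial_t-L)\tilde\bw=\mathcal C'(S)\bw+\e^2\Phi'(S)\Big(d\,\be+\sum d_j\bs_j\Big)=\e^2P\mathbf G,\qquad \|\mathbf G\|_{H^k_+}\lesssim1 .
\end{equation}
To check the last bound, note that in $\mathcal N'(S)\bw$ each factor $\bw_\alpha$ is multiplied by a localized coefficient before $P$ is applied. So $\mathcal N'(S)\bw\in\e PH^k_+$, and its part of higher order lies in $\e^2PH^k_+$. By \eqref{decay}, the other terms arising from \eqref{C} have the same form, except for $\Re W\,(\mathcal N'(S)\bw)_\alpha$. This one lies in $\e\jX^{-1}\cdot\e\jX^{-\frac12+\nu}H^k=\e^2H^k_+$. The sources are treated in the same way.

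\emph{Outside the core.} Consider the harmonic $n$ of $(\tilde w,\tilde q)$, at spatial frequency $\xi=-s^2$, $s>0$. There $\lambda+\partial_t$ has symbol
\[
\zeta=\Re\lambda+i(\Im\lambda+n\omega+\tfrac12s^2).
\]
If $(G,K)$ is the right hand side in \eqref{nfl}, then
\[
\tilde w=\frac{\zeta G-i\xi K}{\zeta^2+s^2},\qquad \tilde q_\alpha=\frac{i\xi(\zeta K+iG)}{\zeta^2+s^2}.
\]
These symbols are bounded by $\langle s\rangle^2\sum_\pm|\zeta\pm is|^{-1}$. The only critical point of $\Im\zeta\pm s$ is $s=1$, with the minus sign. The critical value is away from zero unless $n=1$. Outside the core, therefore, the symbols times $\langle\xi\rangle^{-3}$ have $L^1(d\xi)$ norm $O(\log\frac1\e)$, uniformly in $n$. This bounds their kernels in $L^\infty$. As $\|\mathbf G_n\|_{L^1(dx)}\lesssim\e^{-1}\|\mathbf G_n\|_+$, the part of $\tilde\bw$ outside the core is $O(\e\log\frac1\e)$ in the norms $\|\cdot\|_{k,-}$.

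\emph{The core.} Here $\tilde w_1=-i(\lambda+\partial_t)\tilde q_1+O(\e^2)$, so the core is controlled by $\bff$. The equation \eqref{core} follows from \eqref{second}, \eqref{Dmu} and \eqref{nfl}. This proves (a).

\emph{Regularity.} Let $z$ be bounded. The derivative $\partial_X$, taken at fixed $\theta$, commutes with $P$, $\partial_\alpha$ and $\partial_t$. It also preserves our bounds on the coefficients. If the lower derivatives are bounded, then commuting $\partial_X^j$ adds an $O(\e)$ source in $H^k_+$ to \eqref{L}, and an $O(\e^2)$ source in $PH^k_+$ to \eqref{nfl}. So \eqref{hi} and the steps above bound $\|\partial_X^j\bw\|_{k,-}$ by $1+\|\partial_X^j\bff\|_-$. The last norm is bounded in terms of lower derivatives by the second order equation \eqref{core}. Induction on $j$, together with \eqref{glob}, gives \eqref{bdd} for $\partial_X^j\bw$.

In particular, the frequencies $|\e D_X|\ge\e^{1/2}$ are negligible. For the remaining frequencies the symbols above are uniformly bounded if $n\ge2$. If $n=0$, their $L^1$ norm over $s\le\e^{1/4}$ is $O(\e^{1/4})$. So the part of $\tilde\bw$ outside the core is $O(\e^{5/4})$.

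\emph{The expansion.} By the regularity in $X$, the rules for formal series apply to $\mathcal C'(S)\bw$. We may replace $\tilde\bw$ by its core, with an error $o(\e)$ in $\bg$. Since $\lambda=O(\e^2)$, the resulting expression is the linearization of the one in Lemma~\ref{l:dysthe}, modulo $O(\e^2)$. The source terms are read off from \eqref{second} and \eqref{Dmu}.
\end{proof}

\subsection{The limit equation}
In the range \eqref{range} we have $\e|\mu|,\e|\mu_*|\le\frac32$. The fundamental solution of $\cD_\mu$ is
\[
\frac1{2\mu}\Gamma_\mu,\qquad \Gamma_\mu(X)=e^{i\e\mu^2X/4-\mu|X|},\qquad |\Gamma_\mu|\le e^{-\Re\mu|X|/4}.
\]
Hence $\|f\|_{L^\infty}\lesssim|\mu|^{-1}$ and $\|f^*\|_{L^\infty}\lesssim|\mu_*|^{-1}$. For $z\to1$ we need a better bound. On $X>0$, and similarly on $X<0$, we have
\begin{equation}\label{dir}
f=f(0)\Gamma_\mu+\int_0^\infty\Gamma^D(X,Y)g(Y)\,dY,
\end{equation}
where the Dirichlet kernel satisfies
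\[
\Gamma^D=e^{i\e\mu^2(X-Y)/4}\,\frac{e^{-\mu|X-Y|}-e^{-\mu(X+Y)}}{2\mu},\qquad |\Gamma^D|\lesssim\min(Y,|\mu|^{-1})e^{-\Re\mu|X-Y|/2}.
\]
The terms of size $O(1)$ in \eqref{gexp} decay rapidly. The others are $O(\e)$ in $L^2_+$, so they contribute $O(\e|\mu|^{-\nu})=o(1)$ to \eqref{dir}. Thus $\bff$ is bounded in $L^\infty$ in all cases. If $z\to z_0$, then $\bff$ converges in $L^2_-$, and locally with all derivatives.

In the absence of sources, the limit solves the linearized NLS equation
\begin{equation}\label{H}
(-\partial_X^2+1-z_0\sigma_3-V)\bff=0 .
\end{equation}
As found by Kaup~\cite{Ka}, and as one checks directly, \eqref{H} has the solutions
\[
e^{\mp\mu X}\big((\tanh X\pm\mu)^2,\,-\phi^2\big),\qquad e^{\mp\mu_*X}\big(-\phi^2,\,(\tanh X\pm\mu_*)^2\big).
\]
For $z_0\ne0,1$ they form a basis. Each of them grows exponentially at one end, except for the first two when $z_0>1$, and these growths cannot cancel. When $z_0>1$, our limit is outgoing: its first component is asymptotic to a multiple of $e^{-\mu|X|}$ at each end. No nonzero combination of the first two solutions has this property. For $z_0=1$ the first two solutions coincide with the resonance
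\[
\bff_0=(1-\phi^2,\,-\phi^2).
\]
A basis is then completed by the derivative in $\mu$, which grows linearly. For $z_0=0$ the bounded solutions are spanned by $\bk_1,\bk_2$. Together with Proposition~\ref{p:red}(a), this proves the following.

\begin{lemma}\label{l:01}
If $d=d_1=d_2=0$ and $\|\bw\|_{0,-}=1$, then $z\to0$ or $z\to1$ along a subsequence.
\end{lemma}

\subsection{The symplectic form and the zero modes}
For periodic $\bw,\bv$ with $T\bw=(h,\psi)$ and $T\bv=(h',\psi')$, define the Hermitian form
\[
\Omega(\bw,\bv)=-i\iint(\psi\bar h'-h\bar\psi')\,\frac{d\theta}{2\pi}dX .
\]
The system \eqref{L} is Hamiltonian, so
\begin{equation}\label{skew}
\Omega(\cP_\lambda\bw,\bv)+\Omega(\bw,\cP_{\lambda'}\bv)=(\lambda+\bar\lambda')\,\Omega(\bw,\bv).
\end{equation}
For bounded $z$, Proposition~\ref{p:red} shows that
\begin{equation}\label{hpsi}
h=\tfrac12(fe^{-i\theta}+f^*e^{i\theta})+O(\e),\qquad \psi_\alpha=\tfrac12(fe^{-i\theta}+f^*e^{i\theta})+O(\e)
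\end{equation}
in $L^2_-$. On such leading terms, $\Omega$ equals $\frac12\int(f\bar f'-f^*\bar f'^*)\,dX$, where $(f',f'^*)$ is the envelope of $\bv$.

\begin{lemma}\label{l:zero}
In Lemma~\ref{l:01}, the case $z\to0$ does not occur.
\end{lemma}

\begin{proof}
Suppose that $z\to0$. Write $\bw=c_1\bs_1+c_2\bs_2+\bv$, where the envelope of $\bv$ is orthogonal to $\bk_1,\bk_2$. The vector $(c_1,c_2)$ has a nonzero limit, and $\cP_\lambda\bv=\e^2\frac{iz}8\sum c_j\bs_j$. Hence $\bv'=\bv/(\|\bv\|_{0,-}+|z|)$ satisfies \eqref{seq}. The limit $\bff$ of its envelope is orthogonal to $\bk_1,\bk_2$, and solves
\[
(-\partial_X^2+1-V)\bff=\vartheta\,\sigma_3(c_1\bk_1+c_2\bk_2)
\]
for some $\vartheta$. If $\vartheta=0$, then $\bff=0$ and $\|\bv'\|_{0,-}\to1$, which contradicts Proposition~\ref{p:red}(a). So $\vartheta\neq0$.

By \eqref{skew}, $\Omega(\bw,\bs_j)$ is negligible. By the symmetry of $S$, the first component of $T\bs_j$ is odd in $(\theta,X)$ and the second is even, so $\Omega(\bs_i,\bs_j)=0$. Thus $\Omega(\bv',\bs_j)\to0$.

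To pass to the limit in this pairing, we write the first component of $T\bs_j$ as $\partial_\alpha$ of a localized function. For the nonzero harmonics this is possible up to a negligible error. The zero harmonic is an odd element of $\mathcal R$ of size $O(\e X^{-2})$, hence $O(\e X^{-3})$, so it is possible there too. After an integration by parts only \eqref{hpsi} is needed. With $f_\pm=f\pm f^*$, we obtain
\[
L_+f_+=-2i\vartheta c_1\phi,\qquad L_-f_-=2\vartheta c_2\phi',\qquad \int f_+\phi=\int f_-\phi'=0 .
\]
Now $L_+(\phi+X\phi')=-2\phi$ and $L_-(X\phi)=-2\phi'$, while $\int\phi(\phi+X\phi')=1$ and $\int X\phi\phi'=-1$. This forces $c_1=c_2=0$, a contradiction.
\end{proof}

\section{The internal mode and its radiation}\label{s:mode}

In this section $\bw$ is as in \eqref{seq}, with $d_1=d_2=0$ and $z\to1$.

\subsection{The edge bifurcation}

\begin{proposition}\label{p:edge}
We have $d=O(|\mu|+\e)$, and $\bff\to A\bff_0$ for some constant $A$. Furthermore,
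\begin{equation}\label{edge}
A(\mu-\kappa\e)=-4id+o(|\mu|+\e).
\end{equation}
\end{proposition}

\begin{proof}
Let $\check\Gamma(X)=\Gamma_\mu(-X)$. We pair \eqref{core} bilinearly with $(\check\Gamma-\phi^2,-\phi^2)=\bff_0+(\check\Gamma-1,0)$. First, $\int\check\Gamma\,\cD_\mu f=2\mu f(0)$. Next, since $\bff_0$ solves \eqref{H} with $z_0=1$,
\[
-\int\phi^2(\cD_\mu f+\cD^*_{\mu_*}f^*)=\int V\bff\cdot\bff_0-\e\int\phi^2D_Xf^*+O(|\mu|^2+\e^2).
\]
On the other side we insert \eqref{gexp}, and the term $\int V\bff\cdot\bff_0$ cancels. Since $\check\Gamma-1$ is bounded, and equals $-\mu|X|+O(|\mu|^2\jX^2)$, we get
\begin{equation}\label{pair}
\mu\Big(2f(0)+\int|X|(V\bff)_1\Big)=\e\int\big(V_1\bff\cdot\bff_0+\phi^2D_Xf^*\big)-8id+o(|\mu|+\e+|d|).
\end{equation}
This shows that $d=O(|\mu|+\e)$. So the limit of $\bff$ is a bounded solution of \eqref{H}, that is, a multiple $A\bff_0$.

For $\bff=\bff_0$ we have $f(0)=0$ and $(V\bff_0)_1=(\phi^2)''$, so the bracket on the left of \eqref{pair} equals $2$. It remains to show that the integral on the right equals $2\kappa$.

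The terms coming from $\Im U_1$, from $c_1,c_2$, and from $\phi^2D_Xf^*$ have odd integrands, and vanish. Put $f_+=1-2\phi^2$, which is the sum of the components of $\bff_0$. Their difference is $1$, and $\phi f_+=\phi''$. The remaining terms are
\[
\int2\phi\,\Re U_1\,(3f_+^2+1)-(f_+^2+1)|D_X|\phi^2-2\phi''|D_X|\phi''\;dX .
\]
One checks that $2\phi(3f_+^2+1)=L_+(4\phi^3-6\phi-4X\phi')$. By \eqref{U1}, the integral becomes
\[
\int\big(16\phi^2-12\phi^4+4X(\phi^2)'-2\big)|D_X|\phi^2\,dX-2\|\phi\|_{\dot H^{5/2}}^2 .
\]
The constant contributes zero. So does $X(\phi^2)'$, by the scale invariance of $\dot H^{1/2}$. Using $12\phi^4=8\phi^2-2(\phi^2)''$, we are left with
\[
2\big(4\|\phi^2\|^2_{\dot H^{1/2}}-\|\phi^2\|^2_{\dot H^{3/2}}-\|\phi\|^2_{\dot H^{5/2}}\big).
\]
The Fourier transforms of $\phi$ and $\phi^2$ are $\pi\sech\frac{\pi\xi}2$ and $\pi\xi/\sinh\frac{\pi\xi}2$. Expanding in exponentials, the three squared norms are
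\[
\frac{24\,\zeta(3)}{\pi^3},\qquad \frac{480\,\zeta(5)}{\pi^5},\qquad \frac{450\,\zeta(5)}{\pi^5}.
\]
The total is $2\kappa$.
\end{proof}

\subsection{The moment identity}
The coupling to long waves is much smaller than the errors in Proposition~\ref{p:red}. To compute it we use an exact identity.

\begin{lemma}\label{l:moment}
Assume \eqref{euler}, and let $(h,\psi)$ solve \eqref{L}. For $\xi>0$, set $\Theta=e^{-i\xi Z}$ and $m=\int h\Theta\,d\alpha$. Then
\begin{equation}\label{moment}
m_{tt}+\xi m=-\xi\int r^*_\alpha\bar R\,\Theta\,d\alpha-\xi^2\int h\bar R^2\Theta\,d\alpha,\qquad r^*=2\bar P\psi .
\end{equation}
\end{lemma}

\begin{proof}
Since $\Theta$ is holomorphic, $|D|\Theta=\xi Z_\alpha\Theta$. Also $D_t\Theta=-i\xi\bar R\Theta$. Hence
\[
m_t=\xi\int(\psi Z_\alpha-ih\bar R)\Theta\,d\alpha .
\]
Using \eqref{euler} and \eqref{L} once more, we compute
\begin{align*}
\frac d{dt}\int\psi Z_\alpha\Theta&=-\int(\fa hZ_\alpha+\psi_\alpha\bar R)\Theta,\\
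-i\frac d{dt}\int h\bar R\Theta&=\int(\fa hZ_\alpha-h-i\bar R|D|\psi-\xi h\bar R^2)\Theta .
\end{align*}
We add these, and note that $\psi_\alpha+i|D|\psi=r^*_\alpha$.
\end{proof}

For $h,\psi\in L^2$ the identity holds in $L^2_{loc}(d\xi)$, by density. The conjugate identity applies to $\xi<0$.

\subsection{The Fermi golden rule}

\begin{proposition}\label{p:fgr}
Suppose that $A=1$ and $\mu/\e\to\mu_0\in(0,\infty)$. Then
\begin{equation}\label{fgr}
2\e\,\Omega(\bw,\bw)=\frac{1+o(1)}{\mu_0}-\frac{\gamma}{\kappa\Re\lambda}\Big(1+o(1)+O(\e^{-4}|d|+\e^{-8}|d|^2)\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $\lambda=\beta-i\sigma$. Then $\sigma=(1+o(1))\e^2/8$ and $\beta=o(\e^4)$. We split $\Omega(\bw,\bw)=2\Im\iint\psi\bar h$ into harmonics.

\emph{Short waves.} We use \eqref{diff} and the proof of Proposition~\ref{p:red}(b). The harmonics $n\geq2$ of $(\tilde w,\tilde q)$ are $O(\e^2)$ in $L^2$, and those with $n<0$ are negligible. Also $\|f^*\|_{H^1}\lesssim1$, since $\mu_*\to\sqrt2$.

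For $f$ we use \eqref{dir}. We have $\|\Gamma^D(\cdot,Y)\|_{L^2}\lesssim\e^{-1/2}\min(Y,\e^{-1})$ and $\int_0^\infty Y(\phi^2)''dY=1$. Dominated convergence then shows that $f(X/\e)\to e^{-\mu_0|X|}$ in $L^2$. Hence the nonzero harmonics contribute
\[
\tfrac12\|f\|_{L^2}^2+o(\e^{-1})=\frac{1+o(1)}{2\mu_0\e}.
\]

\emph{Long waves.} Let $\hat h(\xi)=\int h_0e^{-i\xi x}dx$, and define $\hat\psi$ in the same way. The zero harmonic contributes $\frac\e\pi\Im\int\hat\psi\,\overline{\hat h}\,d\xi$, and only $|\xi|\le\frac14$ matters. The terms $bh$, $b\psi_\alpha$ and $(\fa-1)h$ are bounded in $L^1(dx)$, and $T\be$ has no zero harmonic. With $\zeta=\lambda-i\xi/2$, the equation \eqref{L} therefore gives
\[
\zeta\hat h-|\xi|\hat\psi=O(|\xi|),\qquad \zeta\hat\psi+\hat h=O(1).
\]
It follows that
\begin{equation}\label{crude}
|\hat h|\lesssim\frac{|\xi|}{|\zeta^2+|\xi||},\qquad |\hat\psi|\lesssim\frac{\sigma+|\xi|}{|\zeta^2+|\xi||}.
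\end{equation}
Let $I=\{\sigma^2/2\le|\xi|\le2\sigma^2\}$. Outside $I$ the denominator is $\gtrsim\sigma^2+|\xi|$, so that region contributes $O(\e)$. On $I$ we use $\hat\psi=(-\hat h+O(1))/\zeta$ and Cauchy--Schwarz. The zero harmonic thus contributes
\begin{equation}\label{long}
-\frac{(1+o(1))\e}{\pi\sigma}\int_I|\hat h|^2d\xi+O(1).
\end{equation}

\emph{The source of the long waves.} We apply Lemma~\ref{l:moment} to $e^{\lambda t}\bw$, for $\xi\in I$, $\xi>0$. We multiply by $e^{-\zeta t}$ and average over a period. The left hand side becomes $(\zeta^2+\xi)m_0$, where
\[
m_0=\int(he^{-i\xi W})_0\,e^{-i\xi x}dx .
\]
Interpolating between the two bounds in \eqref{bdd} gives $\iint|hW|\,d\theta\,dx\lesssim\e^{-1/2}$. So $m_0-\hat h=O(\xi\e^{-1/2})$, and we may replace $\hat h$ by $m_0$ in \eqref{long}.

On the right of \eqref{moment} we expand $e^{-i\xi W}$ in powers of $\xi$. The term of first order is $-\xi\int(r_\alpha^*\bar R)_0e^{-i\xi x}dx$. Both factors are antiholomorphic, so only their frequencies in $(0,\xi)$ enter. The nonzero harmonics of $\bar R$ have frequencies at least $\frac34$, and $\|R_0\|_{L^1(dx)}\lesssim\e^2$ by \eqref{harm}. By \eqref{crude}, this term is therefore bounded by
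\[
\xi^2\e^2\int_0^\xi|\hat\psi|\lesssim\xi^2\e^2\sigma\log\tfrac1\e=o(\xi^2\e^2).
\]
The terms of order three and higher are $O(\xi^3\e^2)$. The term of second order is
\[
-\xi^2\int\big(h\bar R^2-iW\bar R\,r^*_\alpha\big)_0\,e^{-i\xi x}dx .
\]
To evaluate it, we use $\bw=\tilde\bw+2P[\Re W\,\bw_\alpha+\Re w\,S_\alpha]$ and Proposition~\ref{p:red}(b). With $A_0=\phi/\sqrt2$, these give
\[
h_2=\e A_0f+o(\e),\qquad (r^*_\alpha)_{-1}=f^*+O(\e),\qquad (r^*_\alpha)_0=o(\e).
\]
The harmonics $h_n$, $n\ge3$, are $o(\e)$, and the positive harmonics of $r^*$ are negligible. For the soliton we have $R_1=\e A_0+O(\e^2)$, $W_2=i\e^2A_0^2+O(\e^3)$ and $R_0=O(\e^3)$. So the zero harmonic in the integrand is $\e^3A_0^3(f+f^*)+o(\e^3)$ in $L^1(dX)$. Since $\xi/\e\to0$ and $\int\phi^3(1-2\phi^2)=-\pi/4$, the second order term equals
\[
\xi^2\e^2\big(2^{-7/2}\pi+o(1)\big).
\]

It remains to account for the source $(f_1,f_2)=\e^2d\,T\be$. It adds
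\[
\frac d{dt}\int f_1\Theta+\xi\int(f_2Z_\alpha-if_1\bar R)\Theta
\]
to \eqref{moment}. As $f_1$ and $f_2$ lie in the first harmonic, a nonzero average needs one more factor of the soliton. So the contribution is $O(\xi\e^2|d|)$. The case $\xi<0$ is the same, with $f$ and $f^*$ interchanged. Altogether, on $I$,
\[
(\zeta^2+|\xi|)m_0=2^{-7/2}\pi\,\xi^2\e^2\big(1+o(1)+O(\e^{-4}|d|)\big).
\]

\emph{Conclusion.} Since $\zeta^2+|\xi|=|\xi|-(\sigma+\xi/2)^2+\beta^2-2i\beta(\sigma+\xi/2)$, we have
\[
\int_I\frac{\xi^4\,d\xi}{|\zeta^2+|\xi||^2}=(1+o(1))\frac{\pi\sigma^7}{\beta}.
\]
So the main term in \eqref{long} is
\[
-\frac{2^{-7}\pi^2\e^5\sigma^6}{\beta}=-(1+o(1))\frac{2^{-25}\pi^2\e^{17}}{\beta}=-(1+o(1))\frac{\gamma}{2\kappa\e\beta}.\qedhere
\]
\end{proof}

\section{Bounds for the linearized flow}\label{s:lin}

Here we prove Theorem~\ref{t:lin}.

\subsection{The resolvent bound}

\begin{proposition}\label{p:res}
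There is an $M$ such that the following holds for $\e<1/M$. If $\Re\lambda\ge\e^N$, $|\Im\lambda|\le\omega/2$ and $|\Re\lambda-\gamma|\ge\delta\gamma$, then $\cP_\lambda$ is invertible and
\[
\|\bw\|_{\cX^3}\le\e^{-M}\|\cP_\lambda\bw\|_{H^M_{t,\alpha}} .
\]
\end{proposition}

\begin{proof}
By Proposition~\ref{p:hi}(a), it suffices to prove the estimate for smooth $\bw$ and in the range \eqref{range}. Suppose that it fails for every $M$. By Proposition~\ref{p:hi}(b) we obtain a sequence as in \eqref{seq}, with $d=d_1=d_2=0$ and $\|\bw\|_{0,-}=1$.

Lemmas~\ref{l:01} and~\ref{l:zero} show that $z\to1$. In Proposition~\ref{p:edge} we have $A\ne0$, by Proposition~\ref{p:red}(a), and we may normalize $A=1$. Then \eqref{edge} gives $\mu/\e\to\kappa$. By \eqref{skew}, $\Omega(\bw,\bw)$ is negligible. Now \eqref{fgr} forces $\Re\lambda/\gamma\to1$, a contradiction.
\end{proof}

\subsection{The unstable Floquet exponent}
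We claim that, for small $\e$, the operator $\cP_\lambda$ has a nontrivial kernel at some point of the rectangle
\[
|\Re\lambda-\gamma|\le\delta\gamma,\qquad \tfrac14\kappa^2\e^2\le1-\Re z\le4\kappa^2\e^2 .
\]
Suppose not, for a sequence $\e\to0$. Then $\bw_\lambda=\cP_\lambda^{-1}(\e^2\be)$ is continuous on the rectangle. Let $\bw=d\,\bw_\lambda$, with $\|\bw\|_{0,-}+|d|=1$.

Along any sequence of points of the rectangles, Proposition~\ref{p:edge} gives $d=O(\e)$ and $A\ne0$. We again normalize $A=1$, so that $\Omega(\bw,\be)\to\frac12$. Hence, for small $\e$, the function
\[
\Delta(\lambda)=\frac1{\Omega(\bw_\lambda,\be)}=\frac d{\Omega(\bw,\be)}
\]
is continuous and nonzero on the rectangle. By \eqref{edge} and \eqref{skew},
\begin{equation}\label{Delta}
\Delta=\tfrac i2(\mu-\kappa\e)+o(\e),\qquad \Re\Delta=(4+o(1))\,\e^{-2}\Re\lambda\ \Omega(\bw,\bw).
\end{equation}

On the two sides where $\Re z$ is constant, $\mu/\e$ tends to $\kappa/2$ and $2\kappa$, respectively. So $\Im\Delta$ has opposite signs on these sides.

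Consider next a point of one of the other two sides at which $\Delta$ is real. There $\mu/\e\to\kappa$. By \eqref{fgr} and \eqref{Delta},
\[
|d|\lesssim|\Re\Delta|\lesssim\e^{15}(1+\e^{-8}|d|^2).
\]
Since $d=O(\e)$, this gives $d=O(\e^{15})$. Using \eqref{fgr} again, we see that $\Delta$ has the sign of $\Re\lambda-\gamma$. Thus $\Delta$ avoids $[0,\infty)$ on the left side and $(-\infty,0]$ on the right side.

It follows that $\Delta$ has winding number $\pm1$ along the boundary. This is impossible for a continuous function without zeros, and the claim is proved. The $H^k$ bounds for the eigenfunction follow from Proposition~\ref{p:hi}(c). This proves Theorem~\ref{t:lin}(b).

\subsection{The evolution}
Let $\bF(t,x)$ be smooth and compactly supported in time. Let $\bF_\lambda$ be the periodization in $t$ of $e^{-\lambda t}\bF$. For $\beta=\e^N$ and for $\beta=(1+\delta)\gamma$, define
\[
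\mathcal G_\beta\bF=\frac1{i\omega}\int_{\beta-i\omega/2}^{\beta+i\omega/2}e^{\lambda t}\,\cP_\lambda^{-1}\bF_\lambda\,d\lambda .
\]
Then $(\partial_t-\cA)\mathcal G_\beta\bF=\bF$. By Plancherel's theorem and Proposition~\ref{p:res},
\begin{equation}\label{green}
\|e^{-\beta t}\mathcal G_\beta\bF\|_{L^2_tH^3}\lesssim\e^{-M}\|e^{-\beta t}\bF\|_{H^M_{t,\alpha}} .
\end{equation}
The integrand is $i\omega$-periodic in $\lambda$. By the analytic Fredholm theorem it is meromorphic for $\Re\lambda>0$, with poles of finite rank. There are no poles with $\Re\lambda\ge(1+\delta)\gamma$, so $\mathcal G_{(1+\delta)\gamma}\bF$ is the forward solution. It differs from $\mathcal G_{\e^N}\bF$ by finitely many residues. These lie in a finite dimensional space $\mathcal E$ of smooth solutions, which decay exponentially as $t\to-\infty$.

Given $\bw_0$ and $s$, let $\vartheta(t)$ be a smooth function equal to $0$ for $t\le s$ and to $1$ for $t\ge s+1$. Take $\bF=\vartheta'\,\cU(\cdot,s)\bw_0$. Its $H^M_{t,\alpha}$ norm is controlled by $\|\bw_0\|_{H^{M+2}}$, and the forward solution is $\vartheta\,\cU(\cdot,s)\bw_0$. We define
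\[
\cU^u(\cdot,s)\bw_0=\big(\mathcal G_{(1+\delta)\gamma}-\mathcal G_{\e^N}\big)\bF\in\mathcal E .
\]
This equals $-\mathcal G_{\e^N}\bF$ for $t\le s$, and $\cU(\cdot,s)\bw_0-\mathcal G_{\e^N}\bF$ for $t\ge s+1$. After increasing $M$, parts (a) and (c) of Theorem~\ref{t:lin} follow from \eqref{green}, the energy estimate on unit time intervals, and Proposition~\ref{p:hi}(c).

\section{The exact solutions}\label{s:exact}

Let $N$, $\delta$ and $M\ge10$ be as in Theorem~\ref{t:lin}, and let $k\ge4(M+2)$. Let $u$ solve \eqref{ww} on an interval of length at most $\e^{-N}$, with $\|u\|_{H^{k+1}}\le1$ initially. The difference $\bw=u-S$ satisfies
\[
\bw_t=\cA\bw+\bn,\qquad \|\bn\|_{H^M}\lesssim\|\bw\|_{H^{M+2}}^2+O(\e^\infty),
\]
as long as $\|\bw\|_{H^{M+2}}\le1$. We combine Proposition~\ref{p:top} with interpolation and a continuity argument. This shows that there are $p_*$ and $C$, depending only on $k$ and $N$, with the following property. As long as $\|\bw\|_{L^2}\le\e^{p_*}$, the solution can be continued, and
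\begin{equation}\label{nl}
\|\bw\|_{H^k}\le\e^{-C},\qquad \|\bw\|_{H^{M+2}}\le\e^{-C}\|\bw\|_{L^2}^{\frac34},\qquad \|\bn\|_{H^M}\le\e^{-C}\|\bw\|_{L^2}^{\frac32}+O(\e^\infty).
\end{equation}

\subsection{Proof of Theorem~\ref{t:main}(a)}
Take $N=20$ and $\beta=(1+\delta)\gamma$, and assume that $\|\bw(0)\|_{H^{k+1}}\le\e^p$. By Duhamel's formula, Theorem~\ref{t:lin}(a) and \eqref{nl},
\[
\|\bw(t)\|_{L^2}\le\e^{p-M}e^{\beta t}+\e^{-C}\int_0^te^{\beta(t-s)}\big(\|\bw(s)\|_{L^2}^{\frac32}+\e^{2p}\big)\,ds .
\]
After increasing $p_*$, a bootstrap argument gives
\begin{equation}\label{stab}
\|\bw(t)\|_{L^2}\le2\e^{p-M}e^{\beta t},
\end{equation}
for as long as the right hand side is at most $\e^{p_*}$. For $t\le(1-\delta)T_\e$ it is at most $2\e^{\delta^2p-M}$. If $p$ is large, the conclusion follows from the second bound in \eqref{nl}.

\subsection{Proof of Theorem~\ref{t:main}(b)}
We now use \eqref{nl}, \eqref{stab} and Theorem~\ref{t:lin}(a) only with $N=20$ and $\delta=\frac18$, so that the constants in them are absolute. By Theorem~\ref{t:lin}(b), we can take a solution $e^{\lambda t}\bv$ with $\Re\lambda\ge(1-\frac\delta2)\gamma$, where $\delta$ is the given number. Let
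\[
u_0=S(0)+\eta\,\Re\bv(0),\qquad y(t)=\eta e^{t\Re\lambda}.
\]
Here the real part is taken in the variables $(h,\psi)$. We choose $\eta=\e^{p+C'}$, with $C'$ depending only on $\delta$, so that $u_0$ is admissible.

Since $\frac32\Re\lambda>\frac98\gamma$, the same bootstrap argument gives an absolute constant $p_2$ such that
\begin{equation}\label{inst}
\|\bw(t)-\eta\,\Re(e^{\lambda t}\bv(t))\|_{L^2}\le\e^{-C}y(t)^{\frac32}\le\tfrac1{10}y(t)\qquad\text{while } y(t)\le\e^{p_2}.
\end{equation}
Choose $t_2$ with $\frac12\e^{p_2}\le y(t_2)\le\e^{p_2}$ and $\|\bv(t_2)\|_{L^2}=1$. For large $p$ we have $t_2\le(1+\delta)T_\e$. Multiplying $\bv$ by $i$ if needed, we get $\|\bw(t_2)\|_{L^2}\ge\frac25y(t_2)$.

Next choose $t_1<t_2$, differing from $t_2$ by a multiple of the period, with $\frac1{20}\le y(t_1)/y(t_2)\le\frac1{10}$. Then \eqref{inst} gives $\|\bw(t_1)\|_{L^2}\le\frac15y(t_2)$.

Suppose that $\|u(t_1)-S'(t_1)\|_{L^2}\le\e^{p_0}$ for some space-time translate $S'$ of $S$. We interpolate with Proposition~\ref{p:top} at the level $2k+2$, and find $\|u(t_1)-S'(t_1)\|_{H^{k+1}}\le\e^{p_0/2-C}$. Since $t_2-t_1\lesssim\gamma^{-1}$, the bound \eqref{stab} for $S'$ gives
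\[
\|u(t_2)-S'(t_2)\|_{L^2}\le\e^{p_0/2-C}.
\]
By periodicity, $\|S'-S\|_{L^2}$ has the same value at $t_1$ and $t_2$. Hence
\[
\tfrac25y(t_2)\le\tfrac15y(t_2)+2\e^{p_0/2-C}.
\]
This is false if $p_0$ is a large enough absolute constant. So (b) holds at time $t_1$.

\subsection{Proof of Theorem~\ref{t:exist}}
We may assume that $N\ge20$, and we apply Theorem~\ref{t:lin} with $N+1$. Let $t_\pm=\pm\e^{-N}$, let $k\ge2N$ be as above, and let $p$ be large. Consider the finite dimensional ball
\[
B=\{\bv\in\mathcal E\text{ real}:\ \|\bv(t_-)\|_{H^{k+1}}\le\e^{p+1}\}.
\]
For $\bv\in B$, let $u=S+\bw$ be the solution with $\bw(t_-)=\bv(t_-)$. By \eqref{nl}, it exists in $[t_-,t_+]$ at least as long as $\|\bw\|_{L^2}\le3\e^p$.

Let $\chi_0$ be a continuous function with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
\vartheta(t)=\chi_0\Big(\e^{-p}\sup_{t_-\le s\le t}\|\bw(s)\|_{L^2}\Big),\qquad \Psi(\bv)=-\int_{t_-}^{t_+}\cU^u(\cdot,s)\,\vartheta(s)\bn(s)\,ds\ \in\mathcal E .
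\]
The map $\Psi$ is continuous, by continuous dependence on the data. By \eqref{nl} and Theorem~\ref{t:lin}(c), we have $\|\Psi(\bv)(t_-)\|_{H^{k+1}}\le\e^{3p/2-C}$. So $\Psi$ maps $B$ into itself, and it has a fixed point by Brouwer's theorem.

For this fixed point, and as long as $\vartheta=1$, Duhamel's formula reads
\[
\bw(t)=\int_{t_-}^t(\cU-\cU^u)(t,s)\bn(s)\,ds-\int_t^{t_+}\cU^u(t,s)\vartheta(s)\bn(s)\,ds .
\]
Theorem~\ref{t:lin}(c) now gives $\|\bw(t)\|_{L^2}\le\e^{3p/2-C}\le\e^{p+1}$. Hence $\vartheta=1$ on all of $[t_-,t_+]$. Interpolating with the $H^k$ bound in \eqref{nl}, we obtain $\|\bw\|_{H^N}\le\e^N$. This completes the proof.

\end{document}
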